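\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\cB{{\mathcal B}}\def\cD{{\mathcal D}}\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}\def\cK{{\mathcal K}}\def\cL{{\mathcal L}}
\def\cR{{\mathcal R}}\def\cZ{{\mathcal Z}}
\def\bbN{{\mathbb N}}\def\bbZ{{\mathbb Z}}\def\bbQ{{\mathbb Q}}
\def\bbF{{\mathbb F}}\def\bbC{{\mathbb C}}\def\bbD{{\mathbb D}}\def\bbK{{\mathbb K}}
\def\bQ{{\mathbf Q}}\def\bU{{\mathbf U}}\def\bB{{\mathbf B}}\def\bA{{\mathbf A}}
\def\bK{{\mathbf K}}\def\bb{{\mathbf b}}\def\ff{{\mathbf f}}
\def\hU{\widehat{\mathbf U}}\def\tU{\widetilde{\mathbf U}}
\def\rC{{\rm C}}\def\rD{{\rm D}}\def\rE{{\rm E}}\def\rF{{\rm F}}
\def\rG{{\rm G}}\def\rX{{\rm X}}\def\rY{{\rm Y}}\def\sR{{\mathsf R}}
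\def\red{{\rm red}}\def\re{{\rm re}}\def\ad{{\rm ad}}\def\pt{{\rm pt}}\def\pr{{\rm pr}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Irr}{Irr}\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\str}{str}\DeclareMathOperator{\coker}{coker}
\newcommand{\sh}[1]{[\![#1]\!]}

\begin{document}

\title[Sheaf realization in Kac-Moody type]{Sheaf realization of Bridgeland's composition algebra of Kac-Moody type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fang, Lan and Xiao realized Bridgeland's Hall algebra of a Dynkin quiver by perverse sheaves. We treat an arbitrary acyclic quiver. Using perverse sheaves on varieties of two-periodic complexes, we realize the composition subalgebra of Bridgeland's Hall algebra, that is, the whole quantum group of a symmetric Kac-Moody algebra. We obtain a bar-invariant basis of the quantum group which contains the dual canonical bases of both halves and is permuted by the braid group. Products of those basis elements which lie in the integral subalgebra generated by the real root vectors have positive expansions. In Dynkin type this covers the whole basis. An example shows that integrality of all structure constants is impossible in general.
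\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

\subsection{Background}

A finite acyclic quiver $\bQ$ gives rise to a symmetric Kac-Moody algebra and to its quantum group $\bU$. The half $\bU^+$ has two classical models, and both exist for every $\bQ$. By Ringel \cite{Ri} and Green \cite{Gr}, it is the composition subalgebra of the Hall algebra of $\bQ$. By Lusztig \cite{Lu91}, it is a Grothendieck group of perverse sheaves, in which the simple objects form the canonical basis.

Bridgeland \cite{Bri} extended the first model to the whole quantum group. He embedded a specialization of $\bU$ into an algebra $\cD\cH^{\red}$ built from two-periodic complexes of projective representations. We call the image the composition subalgebra. It is all of $\cD\cH^{\red}$ when $\bQ$ is Dynkin. Bridgeland asked for a counterpart of his construction in terms of sheaves.

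For Dynkin quivers there are two answers. Qin \cite{Qin} used cyclic quiver varieties and obtained a basis of $\bU$ with positive structure constants; see also \cite{SS}. Fang, Lan and Xiao \cite[Theorems 1.1 and 1.3]{FLX} used a restriction functor on varieties of projective complexes, and recovered $\cD\cH^{\red}$, with a basis, from the dual of a Grothendieck group. Lu and Pan identified Qin's basis with the double canonical basis of Berenstein and Greenstein \cite{BG} and proved that the braid group permutes it; see \cite{LPa} and the account in \cite{CLPRW}. Chen, Lu, Pan, Ruan and Wang \cite{CLPRW} proved the braid invariance for all finite types by algebraic means.

Much less is known outside finite type. The double canonical basis is defined for all symmetrizable types, but in general it is not braid invariant, as noted after \cite[Conjecture 1.15]{BG}. In the introduction of \cite{LPa}, Lu and Pan expect an integral, bar-invariant and braid invariant extension of the dual canonical basis to exist beyond type ADE, and to be positive in symmetric types. Related results in Kac-Moody type concern other algebras: see \cite{KKOP} for braid symmetries of global bases of bosonic extensions, and \cite{FH} for positivity in the modified quantum group.

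\subsection{Main result}

Let $\bQ$ be any finite acyclic quiver. We keep the plan of \cite{FLX}, which is to restrict, dualize and localize, and we change two things.

First, we use the variety $\rX_\nu$ of \emph{all} two-periodic complexes of representations of dimension $\nu$. The projective complexes form an open subset. We consider the sheaves whose trace functions depend only on the cohomology of a complex and on the ranks of its differentials. Unlike sheaves on the projective locus, they can be Fourier transformed in the ordinary way. Among them is a finite set $\cI_\nu$ of intersection complexes, each obtained from a pair of Lusztig's sheaves and a pair of ranks.

Second, the restriction of such a sheaf need not be a sum of external products of sheaves of the same kind. We therefore take the Grothendieck group modulo numerical equivalence (Definition \ref{numerical}). We denote the quotient by $\cK_\nu$. Its coefficient ring $\cR\subset\bbQ(v^{1/2})$ consists of the rational functions which can be specialized at every finite extension of the ground field.

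\begin{theorem}[={\bf Theorems \ref{coalgebra} and \ref{realization}}]
The $\cR$-module $\cK_\nu$ is free with basis $\cI_\nu$. The restriction functors make $\cK=\bigoplus_\nu\cK_\nu$ a coalgebra. In the dual algebra $\cK^*$, the dual basis elements attached to acyclic complexes satisfy the Ore conditions. The localization $\cD\cK^*$ is an $\cR$-form of the Drinfeld double $\tU$, and its reduced quotient $\cD\cK^{*,\red}$ is an $\cR$-form of $\bU$. Their specializations are the composition subalgebras of Bridgeland's algebras $\cD\cH$ and $\cD\cH^{\red}$.
\end{theorem}

The basis dual to $\bigsqcup_\nu\cI_\nu$ extends to a basis $\bB$ of $\tU$.

\begin{theorem}[={\bf Proposition \ref{first properties} and Theorem \ref{symmetry}}]
Every element of $\bB$ is bar-invariant, and $\bB$ contains the rescaled dual canonical bases of $\bU^+$ and $\bU^-$. The basis $\bB$ does not depend on the orientation of $\bQ$. It is permuted by the braid group, by the Chevalley involution and by the anti-involution fixing the $E_i,F_i$. Its image in $\bU$ is a basis with the same properties.
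\end{theorem}

Let $\bU^{\re}\subset\tU$ be the $\bbZ[v^{\pm1/2}]$-subalgebra generated by the Cartan monomials and all braid group translates of the $E_i,F_i$. Put $\bB^{\re}=\bB\cap\bU^{\re}$.

\begin{theorem}[={\bf Theorem \ref{positivity}}]
Every product of elements of $\bB^{\re}$ is a linear combination of $\bB$ with coefficients in $\bbN[v^{\pm1/2}]$. The set $\bB^{\re}$ is stable under the braid group. It contains all real root vectors, the dual canonical bases of all quantum unipotent subgroups $\bU^\pm(w)$, and the part of $\bB$ belonging to any full Dynkin subquiver.
\end{theorem}

For a Dynkin quiver, $\bB^{\re}=\bB$, and we recover the algebra and the basis of \cite{FLX} (Proposition \ref{Dynkin}). In general, the theorems give the bar-invariance and braid invariance expected in \cite{LPa}, but only part of the expected positivity. Some restriction is necessary: for the Kronecker quiver, no basis containing the two dual canonical bases and the Cartan monomials has integral structure constants (Proposition \ref{Kronecker}). We work in a fixed characteristic, and we do not prove that $\bB$ is independent of this choice.

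Several ingredients come from earlier work. The use of Braden's theorem for complexes is from \cite{FLX}. The Hall algebra of all complexes is the semi-derived Hall algebra of Gorsky \cite{Go} and Lu and Peng \cite{LPe}. The normalizations in $\tU$ are those of \cite{BG}. Fourier transforms and almost orthonormality are used as in Lusztig's work on $\bU^+$ \cite{Lu93}. Reflection functors were related to the braid group action on the whole quantum group in \cite{SV,XY}. Combining them with Fourier transforms to prove braid invariance is the strategy of \cite{LPa} in type ADE. The proofs of braid invariance in finite type rest on Lusztig's lemma over $\bbZ[v^{\pm1/2}]$. Here denominators prevent this, and Proposition \ref{intrinsic} takes its place.

\subsection{Structure of the paper}

In \S\ref{sec:prelim} we fix notation and state the results that we quote. In \S\ref{sec:sheaves} we introduce the sheaves and the restriction functor. In \S\ref{sec:functions} we describe Bridgeland's Hall algebra by functions on $\rX_\nu$. In \S\ref{sec:realization} we prove the realization theorem. In \S\ref{sec:bases} we construct the basis, in \S\ref{sec:symmetry} we prove its symmetries, and in \S\ref{sec:positivity} its positivity. In \S\ref{sec:comparison} we compare with the Dynkin case.

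\section{Preliminaries}\label{sec:prelim}

Let $\bQ=(I,H,s,t)$ be a finite acyclic quiver, not necessarily connected. It is called Dynkin if all its components are of type ADE. For $\alpha,\beta\in\bbZ[I]$ put
$$\alpha\cdot\beta=\sum_{i}\alpha_i\beta_i,\qquad\langle\alpha,\beta\rangle=\alpha\cdot\beta-\sum_{h}\alpha_{s(h)}\beta_{t(h)}.$$
Put $(\alpha,\beta)=\langle\alpha,\beta\rangle+\langle\beta,\alpha\rangle$, $a_{ij}=(i,j)$ and $s_i\alpha=\alpha-(i,\alpha)i$. The partial order and the $s_i$ are extended to $\bbZ[I]^2$ componentwise.

\subsection{Quantized enveloping algebra}

We follow \cite[\S1]{BG} and \cite[\S2.1]{CLPRW}. Put $\bbK=\bbQ(v^{1/2})$, $\cZ=\bbZ[v^{\pm1/2}]$, $\cZ_+=\bbN[v^{\pm1/2}]$ and $[n]=(v^n-v^{-n})/(v-v^{-1})$. Let $\bA\subset\bbK$ be the local ring of functions $c$ which have a finite value $c(\infty)$ at $v^{1/2}=\infty$.

The $\bbK$-algebra $\hU$ is generated by $E_i,F_i,K_i,K_i'$ for $i\in I$. The $K_i,K_i'$ commute with each other, the $E_i$ and the $F_i$ satisfy the quantum Serre relations, and
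\begin{equation}\label{relations}
\begin{gathered}
K_iE_j=v^{a_{ij}}E_jK_i,\qquad K_iF_j=v^{-a_{ij}}F_jK_i,\\
K_i'E_j=v^{-a_{ij}}E_jK_i',\qquad K_i'F_j=v^{a_{ij}}F_jK_i',\\
E_iF_j-F_jE_i=\delta_{ij}(v^{-1}-v)(K_i-K_i').
\end{gathered}
\end{equation}
Inverting all $K_i,K_i'$ gives $\tU$, and $\bU=\tU/\langle K_iK_i'-1\mid i\in I\rangle$. We grade $\hU$ and $\tU$ by $\bbZ[I]^2$, with $E_i$ in degree $(i,0)$, $F_i$ in degree $(0,i)$, and $K_i,K_i'$ in degree $(i,i)$. For a degree $\nu=(\nu^0,\nu^1)$ put $\wt\nu=\nu^0-\nu^1$. For $\rho=(\gamma,\gamma')\in\bbZ[I]^2$ and $x\in\tU_\nu$ put
\begin{gather*}
K_\rho=\prod_iK_i^{\gamma_i}(K_i')^{\gamma_i'},\qquad\deg\rho=(\gamma+\gamma',\gamma+\gamma'),\qquad\epsilon_\rho=\gamma-\gamma',\\
K_\rho\diamond x=v^{-(\epsilon_\rho,\wt\nu)/2}K_\rho x.
\end{gather*}

The bar-involution is the ring anti-automorphism which inverts $v^{1/2}$ and fixes all generators. It commutes with $K_\rho\diamond-$. The Chevalley involution $\omega$ is the automorphism exchanging $E_i$ with $F_i$ and $K_i$ with $K_i'$. The $\bbK$-linear anti-involution $\sigma$ fixes $E_i,F_i$ and exchanges $K_i$ with $K_i'$. The braid group acts on $\tU$ by the automorphisms
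\begin{gather*}
T_i(K_\rho)=K_{s_i\rho},\qquad T_i(E_i)=(K_i')^{-1}\diamond F_i,\qquad T_i(F_i)=K_i^{-1}\diamond E_i,\\
T_i(E_j)=(v-v^{-1})^{-a}\sum_{r+s=a}(-1)^sv^{r-a/2}\frac{E_i^r}{[r]!}E_j\frac{E_i^s}{[s]!},\qquad T_i(F_j)=\omega T_i(E_j),
\end{gather*}
where $j\ne i$ and $a=-a_{ij}$. These are rescaled lifts of Lusztig's operators $T''_{i,1}$.

\subsection{Mixed equivariant perverse sheaves}

We refer to \cite{BBD,KW}. Fix a finite field $\bbF_q$, a prime $l\nmid q$ and an isomorphism $\overline{\bbQ}_l\cong\bbC$. Define the half Tate twist using $\sqrt q>0$, and write $\sh n=[n](\frac n2)$. Put
$$\Sigma=\{u\in\bbC\mid u^2=-q^{n/2}\text{ for some }n\ge1\}.$$
For $u\in\Sigma$ let $k_u$ be the extension of $\bbF_q$ with $u^4$ elements. In formulas about functions over $k_u$, the symbol $v^{1/2}$ stands for $u$. Let $\cR\subset\bbK$ be the ring of functions without poles on $\Sigma$. The elements $v^n-1$ for $n\geq1$ are units of $\cR$.

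Let a connected algebraic group act on a variety $X$, all over $\bbF_q$. Let $\Irr(X)$ be the set of isomorphism classes of simple equivariant perverse sheaves on $X$, defined over $\bbF_q$ and pure of weight $0$. Let $v$ act by $\sh{-1}$ on the Grothendieck group of mixed equivariant perverse sheaves, and let $\bK(X)$ be its extension of scalars to $\cZ$. This is a free $\cZ$-module with basis $\Irr(X)$. We put $\bK(X)_\cR=\cR\otimes_\cZ\bK(X)$. A class is \emph{effective} if its coefficients lie in $\cZ_+$. A pure complex of weight $0$ has an effective class \cite[5.4.4]{BBD}. Verdier duality $\bbD$ permutes $\Irr(X)$, and we let it invert $v^{1/2}$.

A class $f\in\bK(X)_\cR$ has a Frobenius trace function $f_u$ on $X(k_u)$ for each $u\in\Sigma$. These functions determine $f$, by \cite[Th\'eor\`eme 1.1.2]{La} and the equality $\Sigma=-\Sigma$.

A \emph{twist} of $L\in\Irr(X)$ is a sheaf $L\otimes\lambda$ with $\lambda\in\Irr(\pt)$. The \emph{weight polynomial} is the $\cR$-algebra homomorphism $\mathsf w:\bK(\pt)_\cR\to\cR$ sending each $\lambda\in\Irr(\pt)$ to $1$.

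\begin{lemma}\label{orthogonality}
Let $L\in\Irr(X)$ be self-dual and geometrically simple, and let $T\in\Irr(X\times X')$. Write the class of $C=\pr_{2!}(T\otimes\pr_1^*L)$ as $\sum_{L'\in\Irr(X')}c_{L'}L'$.

{\rm(a)} We have $c_{L'}\in\bbZ[v^{-1}]$ and $c_{L'}(\infty)\ge0$.

{\rm(b)} If $X'$ is a point, then $\mathsf w(C)(\infty)$ is $1$ if $T$ is a twist of $L$, and is $0$ otherwise.
\end{lemma}

\begin{proof}
For a perverse sheaf $N$ on $X'$ we have, over $\overline{\bbF}_q$,
$$\Hom(C,N[n])=\Hom(T,\bbD L\boxtimes N[n]).$$
This vanishes for $n<0$, so ${}^pH^n(C)=0$ for $n>0$. By Deligne's theorem $C$ has weights $\le0$. Hence ${}^pH^n(C)$ has weights $\le n$ \cite[5.4.1]{BBD}. Thus only nonpositive powers of $v$ occur, and the constant term is the class of the weight $0$ part of ${}^pH^0(C)$. This proves (a).

If $X'$ is a point, $H^0(C)$ is dual to the geometric $\Hom(T,L)$. A Frobenius eigenvector in this space gives an isomorphism from $T$ to a twist of $L$. In that case $H^0(C)$ is one-dimensional of weight $0$.
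\end{proof}

\subsection{Ringel-Hall algebra and Lusztig's sheaves}\label{sec:Lusztig}

For $\alpha\in\bbN[I]$, let $\rE_\alpha$ be the space of representations of $\bQ$ of dimension $\alpha$, with its group $\rG_\alpha$. Let $\hat A$ be the dimension vector of a representation $A$, and let $S_i$ be the simple representation at $i$. Over $k_u$, put $a_A=|\Aut A|$, and let $g^A_{CD}$ count the subrepresentations of $A$ isomorphic to $D$ with quotient isomorphic to $C$. The twisted Ringel-Hall algebra has the product $1_C1_D=v^{\langle\hat C,\hat D\rangle}\sum_Ag^A_{CD}1_A$.

Let $\ff$ be the integral form of Lusztig's algebra \cite{Lu93}, with scalars extended to $\cR$. It has generators $\theta_i$, a canonical basis $\cB=\bigsqcup_\alpha\cB_\alpha$ and a coproduct $r$. We use the following two results.

(L1) (Ringel, Green \cite{Ri,Gr}; see also \cite[Theorem 1.1]{Bri}.) For $u\in\Sigma$, the assignment $\theta_i\mapsto1_{S_i}$ defines an embedding $x\mapsto x_u$ of $\bbC\otimes_\cR\ff$ into the twisted Ringel-Hall algebra over $k_u$. For $x,y\in\ff$ we have
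\begin{gather*}
r(x)_u(C,D)=v^{\langle\hat C,\hat D\rangle}a_Ca_D\sum_Ag^A_{CD}\frac{x_u(A)}{a_A},\\
(x,y)|_{v^{1/2}=u}=\sum_A\frac{x_u(A)y_u(A)}{a_A}.
\end{gather*}
Here $(x,y)\in\cR$ is Lusztig's form, multiplied in each degree by a power of $v$.

(L2) (Lusztig \cite{Lu91,Lu98}; see also \cite{Sch}.) For $b\in\cB_\alpha$ there is a self-dual $L_b\in\Irr(\rE_\alpha)$ with $(L_b)_u=v^cb_u$ for all $u$, where $c\in\bbZ$ depends only on $\alpha$. Over $\overline{\bbF}_q$ the $L_b$ are simple and pairwise non-isomorphic. If $\bQ$ is Dynkin, they are the intersection complexes of all orbits.

Let $\hU_\cR$ be the $\cR$-subalgebra generated by the $E_i,F_i,K_i,K_i'$, and let $\tU_\cR$ be its localization at the $K_i,K_i'$. Define homomorphisms $x\mapsto x^\pm$ from $\ff$ to $\hU_\cR$ by $\theta_i^+=v^{1/2}E_i/(v^2-1)$ and $x^-=\omega(x^+)$. The relations \eqref{relations} put every word into triangular form. Hence $\hU_\cR$ has the $\cR$-basis $\{K_\rho b_1^+b_2^-\mid\rho\ge0,\ b_1,b_2\in\cB\}$. For the same reason it is presented by two copies of $\ff$, the commuting $K_i,K_i'$, and \eqref{relations}.

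\section{Admissible sheaves and restriction functor}\label{sec:sheaves}

\subsection{Moduli variety of two-periodic complexes}

For $\nu=(\nu^0,\nu^1)\in\bbN[I]^2$ fix an $I\times\bbZ_2$-graded space $V_\nu$ of dimension $\nu$. Put $\rE_\nu=\rE_{\nu^0}\times\rE_{\nu^1}$ and $\rG_\nu=\rG_{\nu^0}\times\rG_{\nu^1}$. Let $\rD_\nu$ be the space of odd $I$-graded endomorphisms $d$ of $V_\nu$, with components $d^j:V_\nu^j\to V_\nu^{j+1}$.

\begin{definition}
We define the $\rG_\nu$-variety
$$\rX_\nu=\{(d,x)\in\rD_\nu\times\rE_\nu\mid d^2=0,\ d_{t(h)}x_h=x_hd_{s(h)}\text{ for all }h\in H\}.$$
\end{definition}

Its points are the two-periodic complexes of representations of dimension $\nu$. We identify $\rE_\nu$ with the closed subset $d=0$. A product $\rX_{\nu'}\times\rX_{\nu''}$ is a variety of the same kind for $\bQ\sqcup\bQ$, so all our definitions and results apply to products. Put
$$m(\nu,\mu)=\sum_{j\in\bbZ_2}\Big(\nu^j\cdot\mu^j+\sum_h\nu^j_{s(h)}\mu^j_{t(h)}\Big).$$
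Then $m(\nu,\nu)=\dim\rG_\nu+\dim\rE_\nu$.

The \emph{rank} of a complex $M$ is $\rk M=(\gamma,\gamma')$, where $\gamma$ and $\gamma'$ are the dimension vectors of the images of $d^1$ and $d^0$. Let $\rX_{\nu,\rho}$ be the locally closed subset of rank $\rho$. Its closure consists of complexes of rank $\le\rho$. Let $W_\rho$ be the acyclic complex of rank $\rho$ in which all $x_h$ vanish. We regard a representation $A$ as a complex in degree $0$, and write $A^*$ when it is placed in degree $1$.

We write $M\sim N$ if $\rk M=\rk N$ and $H^j(M)\cong H^j(N)$ for both $j$. Below, a \emph{chain map} is an even linear map commuting with $d$. It is not required to commute with the $x_h$.

Suppose that $M=M'\oplus W$ as complexes of $I$-graded spaces, with $W$ acyclic of rank $\rho$. Equip $M'$ with the diagonal blocks of the $x_h$. The other blocks do not contribute to cohomology, so
\begin{equation}\label{block}
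M\sim M'\oplus W_\rho.
\end{equation}
In particular $M\sim H^0(M)\oplus H^1(M)^*\oplus W_{\rk M}$.

Let $\nu=\mu+\deg\rho$ with $\mu,\rho\ge0$, and identify $V_\nu=V_\mu\oplus W_\rho$. Consider
$$\rX_\mu\xleftarrow{\ p\ }\rY=\rG_\nu\times\{(d,x)\in\rX_\nu\mid d=d'\oplus d_{W_\rho}\text{ for some }d'\}\xrightarrow{\ \pi\ }\rX_\nu.$$
Here $p$ takes the diagonal blocks on $V_\mu$, and $\pi(g,d,x)=g.(d,x)$. By \eqref{block} we have $\pi(y)\sim p(y)\oplus W_\rho$. Over any field, the image of $\pi$ is the set of complexes of rank $\ge\rho$.

\begin{lemma}\label{smooth}
The morphisms $p$ and $\pi$ are smooth, and the fibers of $p$ are nonempty and geometrically connected. The relative dimensions $e_p,e_\pi$ satisfy
$$\tfrac12\big(m(\nu,\nu)-m(\mu,\mu)\big)+e_\pi-e_p=\tfrac12\big(\langle\wt\mu,\epsilon_\rho\rangle-\langle\epsilon_\rho,\wt\mu\rangle\big).$$
\end{lemma}

\begin{proof}
Write $W=W_\rho$, $\rho=(\gamma,\gamma')$ and $c=\gamma+\gamma'$. Let $N$ be a two-periodic complex of free modules of ranks $(n^0,n^1)$ over any base ring. A chain map $W_i\to N$ is freely determined by its values on a complement of $\ker d$, and dually for $N\to W_i$. So these chain maps form free modules of ranks
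\begin{equation}\label{chain maps}
\gamma_in^1+\gamma_i'n^0\qquad\text{and}\qquad n^0\gamma_i+n^1\gamma_i'
\end{equation}
respectively. The blocks of $x_h$ forgotten by $p$ are arbitrary chain maps from or to $W$. Hence $\rY$ is the product of $\rG_\nu$, $\rX_\mu$ and an affine space. Writing $s,t$ for $s(h),t(h)$, we get
$$e_p=\dim\rG_\nu+\sum_h(\gamma_s\mu_t^1+\gamma_s'\mu_t^0+\mu_s^0\gamma_t+\mu_s^1\gamma_t'+c_sc_t).$$

A point of $\rY$ over $M\in\rX_\nu$ is the same as a pair of $I$-graded chain maps $a:W\to M$ and $b:M\to W$ with $ba=1$, together with a graded isomorphism $V_\mu\cong\ker b$. By \eqref{chain maps}, all pairs $(a,b)$ form a vector bundle of rank $c\cdot(\nu^0+\nu^1)$ over $\rX_\nu$. Its open subset where $ba$ is invertible is the product of $\{ba=1\}$ with the group of chain automorphisms of $W$. This group is smooth of dimension $c\cdot c$. Thus $\{ba=1\}$ is smooth over $\rX_\nu$, and $\rY$ is a principal $\rG_\mu$-bundle over it. So $\pi$ is smooth, and
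$$e_\pi=c\cdot(\nu^0+\nu^1)-c\cdot c+\dim\rG_\mu=\tfrac12(\dim\rG_\nu+\dim\rG_\mu).$$
In the left side of the asserted formula, the dimensions of the groups cancel. The arrow $h$ contributes $\frac12((\epsilon_\rho)_s(\wt\mu)_t-(\wt\mu)_s(\epsilon_\rho)_t)$, as required.
\end{proof}

\subsection{Admissible sheaves}

A function on $\rX_\nu(k_u)$ is \emph{admissible} if it is constant on $\sim$-classes. Let $\bK^{\ad}(\rX_\nu)\subset\bK(\rX_\nu)$ consist of the classes all of whose trace functions are admissible.

Keep the notation above. Taking cohomology is a morphism of stacks $\mathsf h:[\rX_{\nu,\rho}/\rG_\nu]\to[\rE_\mu/\rG_\mu]$. On $\pi^{-1}(\rX_{\nu,\rho})=p^{-1}(\rE_\mu)$, the composite $\mathsf h\pi$ is induced by $p$. So $\mathsf h$ is smooth. For $S\in\Irr(\rE_\mu)$ put $S_\rho=\mathsf h^*S\sh{e_p-e_\pi}$. Then $\pi^*S_\rho\sh{e_\pi}=p^*S\sh{e_p}$ is simple perverse of weight $0$. The functor $\pi^*\sh{e_\pi}$ is $t$-exact and conservative over $\rX_{\nu,\rho}$, so $S_\rho\in\Irr(\rX_{\nu,\rho})$.

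\begin{definition}
Let $\IC(\rho,S)\in\Irr(\rX_\nu)$ be the intermediate extension of $S_\rho$. We put
$$I_{\rho,S}=v^{m(\nu,\nu)/2}\IC(\rho,S)\in\bK(\rX_\nu),$$
and $I_{\rho,S}=0$ if $\rho\not\ge0$. For $f\in\bK(\rX_\nu)$ we put $\bar f=v^{m(\nu,\nu)}\bbD f$.
\end{definition}

Then $\overline{I_{\rho,S}}=I_{\rho,\bbD S}$.

\begin{proposition}\label{admissible basis}
{\rm(a)} Let $I_{\rho',S}$ have degree $\nu=\mu+\deg\rho$, with $\mu,\rho\geq0$. For $M\in\rX_\mu(k_u)$ we have
$$(I_{\rho',S})_u(M\oplus W_\rho)=v^{(\langle\wt\mu,\epsilon_\rho\rangle-\langle\epsilon_\rho,\wt\mu\rangle)/2}(I_{\rho'-\rho,S})_u(M).$$

{\rm(b)} The nonzero $I_{\rho',S}$ of degree $\nu$ form a $\cZ$-basis of $\bK^{\ad}(\rX_\nu)$.
\end{proposition}

\begin{proof}
If $\rho\not\le\rho'$, then $\IC(\rho',S)$ vanishes at all complexes of rank $\ge\rho$. If $\rho\le\rho'$, then $\pi^{-1}(\rX_{\nu,\rho'})=p^{-1}(\rX_{\mu,\rho'-\rho})$, and the two cohomology morphisms agree on this set. Smooth pull-back commutes with intermediate extension, so
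$$\pi^*\IC(\rho',S)\sh{e_\pi}\cong p^*\IC(\rho'-\rho,S)\sh{e_p}.$$
By Lemma \ref{smooth}, in both cases the formula in (a) holds with $\pi(y)$ and $p(y)$ in place of $M\oplus W_\rho$ and $M$, for all $y\in\rY(k_u)$. This proves (a).

Every complex $N$ of rank $\rho$ equals some $\pi(y)$, and then $p(y)\cong H^0(N)\oplus H^1(N)^*$. Thus $I_{\rho',S}$ is admissible. The sheaves $\IC(\rho',S)$ are distinct, by their supports and by (a) with $\rho=\rho'$.

Let $f\ne0$ be admissible, and choose $\rho$ maximal with $f|_{\rX_{\nu,\rho}}\ne0$. This restriction is determined by its pull-back along $\rE_\mu\to\rX_\nu$, $M\mapsto M\oplus W_\rho$. By (a), we can remove it by subtracting a combination of the $I_{\rho,S}$. This changes $f$ only on strata of rank $\le\rho$. Repeating this step proves (b).
\end{proof}

Let $\cL_\mu\subset\Irr(\rE_\mu)$ be the set of sheaves $L_b\boxtimes L_{b'}$ with $b\in\cB_{\mu^0}$ and $b'\in\cB_{\mu^1}$. Put $\cL=\bigsqcup_\mu\cL_\mu$, and define the finite set
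$$\cI_\nu=\{I_{\rho,L}\mid\rho\ge0,\ L\in\cL_\mu,\ \mu+\deg\rho=\nu\}.$$

\subsection{Restriction functor}

Let $\nu=\nu'+\nu''$, and identify $V_\nu=V_{\nu'}\oplus V_{\nu''}$. Let $\iota:\rF\to\rX_\nu$ be the closed subset on which $V_{\nu''}$ is a subcomplex of representations. Let $\kappa:\rF\to\rX_{\nu'}\times\rX_{\nu''}$ take the quotient and the subcomplex. We define
$$\Res^\nu_{\nu',\nu''}=\kappa_!\iota^*\sh{m(\nu',\nu'')}.$$

Let $\cH_u$ be the complex vector space with basis the $\sim$-classes $[M]$ of complexes over $k_u$. We regard admissible functions as linear forms on $\cH_u$. For complexes $M,N$ of dimensions $\nu',\nu''$ put
$$M*N=v^{-m(\nu',\nu'')}\sum_{L\in\kappa^{-1}(M,N)}[L]\in\cH_u.$$
For admissible $f$, the trace formula gives
\begin{equation}\label{trace of Res}
(\Res^\nu_{\nu',\nu''}f)_u(M,N)=f_u(M*N).
\end{equation}
The next lemma is a form of the basic relations in the semi-derived Hall algebra \cite{LPe}. We give a direct proof.

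\begin{lemma}\label{fiber}
The element $M*N$ depends only on $[M]$ and $[N]$. For $N$ of dimension $\mu$ we have
$$W_\rho*N=v^{\langle\epsilon_\rho,\wt\mu\rangle}[N\oplus W_\rho],\qquad N*W_\rho=v^{-\langle\wt\mu,\epsilon_\rho\rangle}[N\oplus W_\rho].$$
\end{lemma}

\begin{proof}
The fiber $\kappa^{-1}(M,N)$ is the vector space of pairs $(c,y)$ of off-diagonal blocks of $(d,x)$, subject to
$$d_Nc+cd_M=0,\qquad d_Ny_h-y_hd_M=x_{N,h}c-cx_{M,h}.$$
Write $M=M'\oplus W$ as in \eqref{block}, with $d=0$ on $M'$ and $W$ of rank $\rho=(\gamma,\gamma')$. Let $\eta$ be a contracting homotopy of $W$, extended by zero on $M'$. Conjugate the complex given by $(c,y)$ by the unipotent matrix with off-diagonal block $-c\eta$. This replaces $c$ by $c(1-\eta d-d\eta)$. So it defines a linear retraction of the fiber onto the subspace $\rF_0=\{c|_W=0\}$, and it preserves isomorphism classes.

The codimension of $\rF_0$ is the dimension of the space of odd cycles in $\bigoplus_i\Hom(W_i,N_i)$. Indeed, each such cycle is a boundary, so it occurs as $c|_W$ in a conjugate of $M\oplus N$.

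For $L\in\rF_0$, restricting $(c,y)$ to $M'$ gives $L'\in\kappa^{-1}(M',N)$. By \eqref{block} we have $L\sim L'\oplus W_\rho$. The linear map $L\mapsto L'$ is onto, since the equation for $y_h|_W$ asks for a primitive of a cycle in the acyclic complex $\Hom(W_{s(h)},N_{t(h)})$. Its kernel consists of the families of chain maps $W_{s(h)}\to N_{t(h)}$. Using \eqref{chain maps}, we obtain
\begin{gather*}
\sum_{L\in\kappa^{-1}(M,N)}[L]=v^{2e}\sum_{L'\in\kappa^{-1}(M',N)}[L'\oplus W_\rho],\\
e=\gamma\cdot\mu^0+\gamma'\cdot\mu^1+\sum_h(\gamma_{s(h)}\mu^1_{t(h)}+\gamma'_{s(h)}\mu^0_{t(h)}).
\end{gather*}
Since $M'\cong H^0(M)\oplus H^1(M)^*$, the right side depends on $M$ only through $[M]$. For $M'=0$ we get the first formula, because $2e-m(\deg\rho,\mu)=\langle\epsilon_\rho,\wt\mu\rangle$. The statements about the second variable follow by passing to dual spaces and to the opposite quiver.
\end{proof}

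\begin{proposition}\label{Res}
The functor $\Res^\nu_{\nu',\nu''}$ preserves admissible classes and effective classes. After exchanging the two factors, we have
$$\overline{\Res^\nu_{\nu',\nu''}f}=\Res^\nu_{\nu'',\nu'}\bar f.$$
\end{proposition}

\begin{proof}
Admissibility follows from \eqref{trace of Res} and Lemma \ref{fiber}. The rest is the argument of \cite[\S6.2]{FLX}. Let $\mathbb G_m\subset\rG_\nu$ scale $V_{\nu''}$. Its fixed locus is $\rX_{\nu'}\times\rX_{\nu''}$, and its attracting locus is $\rF$. Its repelling locus is the analogue of $\rF$ for $(\nu'',\nu')$; denote the corresponding maps by $\iota_-,\kappa_-$. We apply Braden's theorems \cite[Theorems 1 and 8]{Bra} on the vector space $\rD_\nu\times\rE_\nu$. They say that, on equivariant complexes, $\kappa_!\iota^*$ preserves purity and weight, and $\bbD\kappa_!\iota^*\cong(\kappa_-)_!\iota_-^*\bbD$. The powers of $v$ in the formula match because $m$ is bilinear.
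\end{proof}

\section{Bridgeland's Hall algebra via functions}\label{sec:functions}

Graded linear maps $M\to N$ act on $\kappa^{-1}(M,N)$ by conjugation. The stabilizer is $\Hom(M,N)$ and the orbit set is $\Ext^1(M,N)$, both taken in the category of complexes of representations. Hence
$$M*N=v^{\langle\hat M^0,\hat N^0\rangle+\langle\hat M^1,\hat N^1\rangle}\sum_L\frac{|\Ext^1(M,N)_L|}{|\Hom(M,N)|}[L],$$
where $L$ runs over isomorphism classes of middle terms. By Lemma \ref{fiber}, $\cH_u$ is therefore a quotient of the twisted Hall algebra of all two-periodic complexes. In particular it is associative.

Put $K_\rho=[W_\rho]$. By Lemma \ref{fiber}, $K_\rho*K_{\rho'}=K_{\rho+\rho'}$, and $K_\rho*z=v^{(\epsilon_\rho,\wt\mu)}z*K_\rho$ for $z$ of degree $\mu$. Let $\cD\cH_u$ be the localization of $\cH_u$ at the $K_\rho$. It has a basis $[\rho;A,B]$, indexed by $\rho\in\bbZ[I]^2$ and pairs of isomorphism classes of representations. Here $[\rho;A,B]=[A\oplus B^*\oplus W_\rho]$ for $\rho\ge0$, and
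\begin{equation}\label{K action}
K_{\rho'}*[\rho;A,B]=v^{\langle\epsilon_{\rho'},\hat A-\hat B\rangle}[\rho+\rho';A,B].
\end{equation}
Put $\cD\cH_u^{\red}=\cD\cH_u/\langle K_{(i,i)}-1\mid i\in I\rangle$. We define $\diamond$ on $\cD\cH_u$ as on $\tU$. Then Proposition \ref{admissible basis}(a) becomes
\begin{equation}\label{shift}
(I_{\rho',S})_u(K_\rho\diamond z)=(I_{\rho'-\rho,S})_u(z)\qquad(\rho\ge0,\ z\in\cH_u).
\end{equation}

\begin{proposition}\label{Bridgeland}
The algebras $\cD\cH_u$ and $\cD\cH_u^{\red}$ are Bridgeland's localized and reduced Hall algebras of $\bQ$ over $k_u$. There is a ring homomorphism $\phi_u:\tU_\cR\to\cD\cH_u$ with
$$v^{1/2}\mapsto u,\quad E_i\mapsto v^{-1/2}[S_i],\quad F_i\mapsto v^{-1/2}[S_i^*],\quad K_\rho\mapsto K_\rho.$$
Its image spans the composition subalgebra.
\end{proposition}

\begin{proof}
This is known \cite{Bri,Go,LPe}, and we recall why. Projective complexes are closed under extensions, so their twisted Hall algebra maps to $\cH_u$. The two contractible complexes attached to a projective $P$ go to $K_{(\hat P,0)}$ and $K_{(0,\hat P)}$. By \cite[Lemma 4.2]{Bri}, a projective complex is the direct sum of a contractible complex and the minimal projective resolutions of its cohomologies. The dimension vectors of the indecomposable projectives form a basis of $\bbZ[I]$. So a spanning set of Bridgeland's localized algebra is mapped bijectively, up to nonzero scalars, to the basis $[\rho;A,B]$.

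By (L1), the formulas
$$\phi_u(x^+)=\sum_A\frac{x_u(A)}{a_A}[A],\qquad\phi_u(x^-)=\sum_A\frac{x_u(A)}{a_A}[A^*]$$
define homomorphisms on the two copies of $\ff$. The relations \eqref{relations} follow from Lemma \ref{fiber}, from the formula
\begin{equation}\label{cross}
[A]*[B^*]=\sum_{g\in\Hom(A,B)}\big[(0,\widehat{\operatorname{im}g});\ker g,\coker g\big],
\end{equation}
and from its analogue with the degrees exchanged.
\end{proof}

\begin{lemma}\label{standard}
There are elements $s_L\in\hU_{\cR,\mu}$, for $L\in\cL_\mu$, such that
$$\phi_u(s_L)=v^{-m(\mu,\mu)/2}\sum_{M\in\rE_\mu(k_u)}L_u(M)[M]\qquad\text{for all }u\in\Sigma,$$
and such that the $K_\rho\diamond s_L$ with $\rho\ge0$ form an $\cR$-basis of $\hU_\cR$.
\end{lemma}

\begin{proof}
For homogeneous $x,y\in\ff$ put
$$N_u(x,y)=\sum_{A,B}\frac{x_u(A)y_u(B)}{a_Aa_B}[A\oplus B^*].$$
The number of maps $A\to B$ with kernel $A'$, image $C$ and cokernel $B'$ is $a_Cg^A_{CA'}g^B_{B'C}$. Write $r(x)=\sum x_1\otimes x_2$ and $r(y)=\sum y_1\otimes y_2$ with homogeneous terms. Then \eqref{cross} and (L1) give
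$$\phi_u(x^+y^-)=N_u(x,y)+\sum_{|x_1|=|y_2|\ne0}v^{c}(x_1,y_2)\,K_{(0,|x_1|)}*N_u(x_2,y_1),$$
where the integers $c$ depend only on the degrees $|x_j|,|y_j|$. By induction on the degree of $x$, there is an element
$$n(x,y)\in x^+y^-+\sum_iK_i'\hU_\cR$$
of the same degree as $x^+y^-$, with $\phi_u(n(x,y))=N_u(x,y)$ for all $u$. By triangularity in $\rho$, the $K_\rho\diamond n(b,b')$ with $\rho\geq0$ and $b,b'\in\cB$ form a basis.

The order of $\rG_\mu(k_u)$ is the value at $u$ of a unit of $\cR$. So by (L2), a unit multiple of $n(b,b')$ serves as $s_L$ for $L=L_b\boxtimes L_{b'}$.
\end{proof}

\section{Perverse sheaves realization of the composition algebra}\label{sec:realization}

\subsection{Pairing with the quantized enveloping algebra}

Let $\rX'$ be a variety of complexes for a second acyclic quiver. It may be a point.

\begin{lemma}\label{contraction}
For $f\in\bK^{\ad}(\rX_\nu\times\rX')_\cR$ and $x\in\hU_{\cR,\nu}$ there is a unique class $f(x)\in\bK^{\ad}(\rX')_\cR$ with
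$$f(x)_u(N)=f_u(\phi_u(x)\otimes[N])\qquad\text{for all }u\text{ and }N.$$
After extending scalars to $\bbK$, we have $\overline{f(x)}=\bar f(\bar x)$.
\end{lemma}

\begin{proof}
Uniqueness holds because traces determine classes. By linearity, we may assume that $x$ is a word in the generators. If $x=E_i$ or $F_i$, then $\rX_\nu$ is a point, $m(\nu,\nu)=1$ and $f(x)=v^{-1/2}f$. If $x=K_\rho$, then $I_{\rho',S}(x)=I_{\rho'-\rho,S}$, by \eqref{shift} for the union of the two quivers. In both cases $f\mapsto f(x)$ commutes with the bar-involution.

For a product, \eqref{trace of Res} shows that $f(xy)=((\Res f)(x))(y)$, where $\Res$ acts on the factor $\rX_\nu$. Both statements now follow from Proposition \ref{Res} by induction on the length of the word.
\end{proof}

For $f\in\bK^{\ad}(\rX_\nu)_\cR$ and $x\in\hU_{\cR,\nu}$ put
$$\{f,x\}=\mathsf w(f(x))\in\cR.$$
We extend this pairing to $\bbK$, and let different degrees pair to zero. It does not change when a sheaf is replaced by a twist.

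\begin{definition}\label{numerical}
A class $f\in\bK^{\ad}(\rX_\nu)_\cR$ is numerically trivial if $\{f,x\}=0$ for every word $x$ in the generators. We define $\cK_\nu$ to be the quotient of $\bK^{\ad}(\rX_\nu)_\cR$ by the numerically trivial classes, and put
$$\cK=\bigoplus_\nu\cK_\nu,\qquad\cK^*=\bigoplus_\nu\Hom_\cR(\cK_\nu,\cR).$$
\end{definition}

This condition is geometric. It says that the stalk of each iterated restriction of $f$, at any sequence of complexes of the form $S_i$, $S_i^*$, $W_{(i,0)}$, $W_{(0,i)}$, has weight polynomial zero.

\begin{proposition}\label{matrix}
Let $\rho,\rho'\ge0$, $S\in\Irr(\rE_{\mu'})$ and $L\in\cL_\mu$.

{\rm(a)} The element $\{I_{\rho',S},K_\rho\diamond s_L\}$ lies in $\bbZ[v^{-1}]$, and it vanishes unless $\rho\le\rho'$. Its constant term is $1$ if $\rho=\rho'$ and $S$ is a twist of $L$, and is $0$ otherwise.

{\rm(b)} The square matrix of pairings between $\cI_\nu$ and the $K_\rho\diamond s_L$ of degree $\nu$ is invertible over $\cR$ and over $\bA$.
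\end{proposition}

\begin{proof}
(a) We may assume that the degrees agree. By \eqref{shift}, the element equals $\{I_{\rho'-\rho,S},s_L\}$, which is zero unless $\rho\le\rho'$. If $\rho\le\rho'$, Lemma \ref{standard} and the trace formula identify it with the weight polynomial of
$$R\Gamma_c(\rX_\mu,\IC(\rho'-\rho,S)\otimes L).$$
Now apply Lemma \ref{orthogonality} to $L=\IC(0,L)$.

(b) By (a), the matrix is the identity at $\infty$, so it is invertible over $\bA$. It is also block triangular with respect to $\rho$. By (L1) and (L2), the entry $(L',L)$ of a diagonal block is the element of $\cR$ whose value at each $u$ is $\sum_{M\in\rE_\mu(k_u)}L'_u(M)L_u(M)$. The functions $L_u$ are real valued since $u^2$ is real, and they are linearly independent by (L1). So the block is positive definite at every $u\in\Sigma$. Its determinant is therefore a unit of $\cR$.
\end{proof}

\subsection{Grothendieck group and localization}

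\begin{theorem}\label{coalgebra}
{\rm(a)} The $\cR$-module $\cK_\nu$ is free with basis $\cI_\nu$.

{\rm(b)} The external product identifies $\cK_{\nu'}\otimes_\cR\cK_{\nu''}$ with the quotient of $\bK^{\ad}(\rX_{\nu'}\times\rX_{\nu''})_\cR$ by the numerically trivial classes.

{\rm(c)} The restriction functors induce a coassociative comultiplication on $\cK$. The map $x\mapsto\{-,x\}$ is an algebra isomorphism $\hU_\cR\to\cK^*$.
\end{theorem}

\begin{proof}
By definition, the pairing embeds $\cK_\nu$ into $\Hom_\cR(\hU_{\cR,\nu},\cR)$. By Lemma \ref{standard} and Proposition \ref{matrix}(b), it sends $\cI_\nu$ to a basis. This proves (a), and shows that the pairing between $\cK_\nu$ and $\hU_{\cR,\nu}$ is perfect.

The algebra attached to $\bQ\sqcup\bQ$ is $\hU_\cR\otimes\hU_\cR$. Since $\mathsf w$ is multiplicative, $\{f\boxtimes f',x\otimes y\}=\{f,x\}\{f',y\}$. So (b) follows from the perfectness of the pairings for $\bQ$ and for $\bQ\sqcup\bQ$.

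By \eqref{trace of Res} we have $\{\Res f,x\otimes y\}=\{f,xy\}$. Hence $\Res$ preserves numerically trivial classes, and the induced map is the transpose of the multiplication of $\hU_\cR$. This proves (c).
\end{proof}

We identify $\cK^*$ with $\hU_\cR$. Let $\bb_{\rho,L}$, for $\rho\ge0$ and $L\in\cL$, be the basis dual to the $I_{\rho,L}$. By \eqref{shift},
\begin{equation}\label{Cartan}
K_{\rho'}\diamond\bb_{\rho,L}=\bb_{\rho+\rho',L}\qquad(\rho,\rho'\ge0).
\end{equation}
Let $\mathbf1$ be the constant sheaf on the point $\rE_0$. Then $\IC(\rho,\mathbf1)$ is the intersection complex of the set of acyclic complexes of rank $\rho$.

\begin{theorem}\label{realization}
The elements $\bb_{\rho,\mathbf1}$ satisfy the Ore conditions in $\cK^*$. Put
$$\cD\cK^*=\cK^*[\bb_{\rho,\mathbf1}^{-1}\mid\rho\ge0],\qquad\cD\cK^{*,\red}=\cD\cK^*/\langle\bb_{(i,i),\mathbf1}-1\mid i\in I\rangle.$$
These are free $\cR$-modules, and
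$$\bbK\otimes_\cR\cD\cK^*\cong\tU,\qquad\bbK\otimes_\cR\cD\cK^{*,\red}\cong\bU.$$
For every $u\in\Sigma$, specializing $v^{1/2}$ to $u$ gives algebra embeddings
$$\bbC\otimes_\cR\cD\cK^*\hookrightarrow\cD\cH_u,\qquad\bbC\otimes_\cR\cD\cK^{*,\red}\hookrightarrow\cD\cH_u^{\red}.$$
Their images are the composition subalgebras. They are isomorphisms if $\bQ$ is Dynkin.
\end{theorem}

\begin{proof}
By \eqref{Cartan} we have $\bb_{\rho,\mathbf1}=K_\rho$. These elements are not zero divisors, and they commute with homogeneous elements up to powers of $v$. So the localization exists and equals $\tU_\cR$. It has the basis $K_\rho\diamond s_L$ with $\rho\in\bbZ[I]^2$. The central elements $K_{(i,i)}$ generate a group which permutes this basis freely. So the reduced quotient has the basis $K_{(\gamma,0)}\diamond s_L$ with $\gamma\in\bbZ[I]$.

In the same way, $\cD\cH_u$ and $\cD\cH_u^{\red}$ have the bases $K_\rho\diamond[A\oplus B^*]$ and $K_{(\gamma,0)}\diamond[A\oplus B^*]$. The functions $L_u$ are linearly independent, so the maps induced by $\phi_u$ are injective by Lemma \ref{standard}. Their images are described by Proposition \ref{Bridgeland}. If $\bQ$ is Dynkin, the $L_u$ span all invariant functions, so the maps are onto.
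\end{proof}

\section{Bases}\label{sec:bases}

\subsection{Bases of $\tU$ and $\bU$}

In view of \eqref{Cartan}, we define $\bb_{\rho,L}=K_\rho\diamond\bb_{0,L}$ for all $\rho\in\bbZ[I]^2$. These elements form an $\cR$-basis $\bB=\bB(\bQ)$ of $\tU_\cR$. For $J\subset I$, let $\tU_J\subset\tU$ be the subalgebra attached to the full subquiver $\bQ_J$.

\begin{proposition}\label{first properties}
{\rm(a)} Every element of $\bB$ is bar-invariant.

{\rm(b)} Let $\{b^\vee\}$ be the basis of $\ff$ dual to $\cB$. Then $\bB$ contains the $(b^\vee)^\pm$, each multiplied by a power of $v^{1/2}$ which depends only on its degree.

{\rm(c)} The image of $\bB$ in $\bU$ is a basis.

{\rm(d)} We have $\bB\cap\tU_J=\bB(\bQ_J)$.
\end{proposition}

\begin{proof}
For $L\in\cL$ we have $\overline{I_{\rho,L}}=I_{\rho,L}$. Lemma \ref{contraction} gives $\{I_{\rho,L},\bar x\}=\overline{\{I_{\rho,L},x\}}$, which proves (a). In degree $(\alpha,0)$ the variety is $\rE_\alpha$. By (L1) and (L2), $\{I_{0,L_b},x^+\}$ is $(b,x)$ times a fixed power of $v^{1/2}$. The same holds in degree $(0,\alpha)$, and (b) follows. The group generated by the central elements $K_{(i,i)}$ permutes $\bB$ freely, which gives (c). For $\nu$ supported on $J$, the variety $\rX_\nu$, the module $\hU_{\cR,\nu}$ and the pairing are those of $\bQ_J$. This gives (d).
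\end{proof}

Inverting the matrix of Proposition \ref{matrix}, we obtain finite expansions
\begin{equation}\label{expansion}
\bb_{\rho,L}=K_\rho\diamond s_L+\sum_{\rho',L'}c_{\rho',L'}\,K_{\rho'}\diamond s_{L'},
\end{equation}
with $c_{\rho',L'}\in\cR\cap\bA$ and $c_{\rho',L'}(\infty)=0$.

\subsection{Stable classes}

The braid group acts only after localization, so we localize the sheaves as well.

\begin{definition}
A stable class of degree $\nu\in\bbZ[I]^2$ is a family $\Lambda=(\Lambda_u)_{u\in\Sigma}$ of linear forms on the degree $\nu$ parts of the $\cD\cH_u$ with the following property. For each $\rho\in\bbZ[I]^2$ with $\nu+\deg\rho\ge0$, the functions
$$M\mapsto\Lambda_u(K_{-\rho}\diamond[M])$$
are the traces of a class $\Lambda^\rho\in\bK^{\ad}(\rX_{\nu+\deg\rho})$. We call $\Lambda$ effective if all $\Lambda^\rho$ are effective.
\end{definition}

By \eqref{shift}, for $\rho'\in\bbZ[I]^2$ and $S\in\Irr(\rE_\mu)$ there is a stable class $\Lambda_{\rho',S}$ with $\Lambda_{\rho',S}^\rho=I_{\rho'+\rho,S}$. We call these classes \emph{simple}. Again by \eqref{shift}, a nonzero stable class is simple if and only if each $\Lambda^\rho$ is zero or belongs to the basis of Proposition \ref{admissible basis}.

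For $x\in\tU$ put $\{\Lambda,x\}=\{\Lambda^\rho,K_\rho\diamond x\}$ with $\rho$ large. This is independent of $\rho$. The forms $\{\Lambda_{\rho,L},-\}$ with $L\in\cL$ are the coordinate forms of $\bB$. Let $\Xi(\bQ)$ be the set of the forms $\{\Lambda,-\}$ attached to \emph{all} simple stable classes. The definition of $\Xi(\bQ)$ does not involve Lusztig's sheaves, but this set still determines $\bB$.

\begin{proposition}\label{intrinsic}
Let $\bQ'$ be an acyclic quiver with the same underlying graph as $\bQ$. Let $T$ be a $\bbK$-linear bijection of $\tU$ with $\Xi(\bQ')\circ T=\Xi(\bQ)$. Then $T(\bB(\bQ))=\bB(\bQ')$.
\end{proposition}

\begin{proof}
By \eqref{expansion} and Proposition \ref{matrix}(a), $\{\Lambda_{\rho',S},\bb_{\rho,L}\}$ lies in $\bA$. It vanishes at $\infty$ unless $\rho=\rho'$ and $S$ is a twist of $L$. Since $\Xi(\bQ)$ contains the coordinate forms of $\bB$, it follows that
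$$\bA\bB=\{x\in\tU\mid\xi(x)\in\bA\text{ for all }\xi\in\Xi(\bQ)\}.$$
Twists give the same form. So the coordinate forms of $\bB$ are exactly the $\xi\in\Xi(\bQ)$ with $\xi(\bA\bB)=\bA$. The same description holds for $\bQ'$. Hence $T$ matches the two sets of coordinate forms, and therefore the two bases.
\end{proof}

\section{Symmetries}\label{sec:symmetry}

Let $\bQ'$ be an acyclic quiver with the same underlying graph as $\bQ$. We mark objects attached to it with a prime.

\begin{definition}
An $\cR$-algebra automorphism $T$ of $\tU_\cR$ is geometric from $\bQ$ to $\bQ'$ if there are algebra isomorphisms $\Psi_u:\cD\cH_u\to\cD\cH_u'$ with $\Psi_u\phi_u=\phi_u'T$, such that $\Lambda'\mapsto\Lambda'\circ\Psi$ is a bijection on effective stable classes and on simple stable classes.
\end{definition}

This property is preserved by composition and inversion. It implies $\Xi(\bQ')\circ T=\Xi(\bQ)$.

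\subsection{Fourier transform}

\begin{proposition}\label{Fourier}
The identity is geometric from $\bQ$ to $\bQ'$.
\end{proposition}

\begin{proof}
Let $H_1\subset H$ be the set of arrows which are reversed in $\bQ'$. Fix a nontrivial additive character $\psi$ of $\bbF_q$, and extend it to $k_u$ by the trace. Let $\Phi$ be the Fourier-Deligne transform from $\rD_\nu\times\rE_\nu$ to $\rD_\nu\times\rE'_\nu$ in the variables $x_h$, $h\in H_1$, with respect to the supertrace. On functions,
$$(\Phi f)(d,x')=v^{-e(\nu,\nu)}\sum_{(x_h)_{h\in H_1}}f(d,x)\,\psi\Big(\sum_{h\in H_1}\str(x_hx'_h)\Big).$$
Here $x_h=x'_h$ for $h\notin H_1$, and $e(\nu,\mu)=\sum_{h\in H_1}\sum_j\nu^j_{s(h)}\mu^j_{t(h)}$. The transform preserves perversity and purity, and it is a bijection on the sets $\Irr$; see \cite{La} and \cite[Chapter III]{KW}. We use the same letter for the transform from $\rE_\mu$ to $\rE'_\mu$.

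Let $f$ be an admissible function, extended by zero outside $\rX_\nu$. Fix $d$ of rank $\rho$ with $d^2=0$. As a function of $x_h$, $f$ is supported on chain maps and is invariant under adding null-homotopic maps. For odd $z$ we have
$$\str((dz+zd)x'_h)=\str(z(dx'_h-x'_hd)).$$
Hence $(\Phi f)(d,x')=0$ unless all $x'_h$ are chain maps. For chain maps, $\str(x_hx'_h)$ can be computed on cohomology. Thus $\Phi f$ is an admissible function on $\rX'_\nu$. Moreover, with $\mu=\nu-\deg\rho$,
$$(\Phi f)(-\oplus W_\rho)=v^c\,\Phi\big(f(-\oplus W_\rho)\big)\quad\text{on }\rE'_\mu(k_u),$$
where $c$ depends only on $\nu$ and $\rho$. So $\Phi$ is bijective on admissible functions. It also follows that the simple perverse sheaf $\Phi\IC(\rho,S)$ is admissible and is supported in rank $\le\rho$. By Proposition \ref{admissible basis} and the last formula,
\begin{equation}\label{Fourier of IC}
\Phi I_{\rho,S}=I'_{\rho,\Phi S}.
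\end{equation}

Next we check $\Res'\Phi=\Phi\Res$ on functions. On the left, we sum over the off-diagonal blocks of the $x'_h$ for $h\in H_1$. This forces $x_h$ to preserve $V_{\nu''}$, and gives the factor $v^{2e(\nu'',\nu')}$. The remaining sum is the one on the right. The powers of $v$ agree because
$$m'(\nu',\nu'')=m(\nu',\nu'')-e(\nu',\nu'')+e(\nu'',\nu').$$

By \eqref{trace of Res}, the transpose of $\Phi$ is therefore an algebra isomorphism $\cH'_u\to\cH_u$. In degrees supported at one vertex, $\Phi$ is the identity. So this isomorphism matches the images of $E_i,F_i,K_i,K_i'$, and it extends to the localizations. It acts on each $\Lambda^\rho$ by $\Phi$. The proposition now follows from \eqref{Fourier of IC}.
\end{proof}

\subsection{Reflection functor}

Let $i$ be a sink of $\bQ$ which is not an isolated vertex. Let $\bQ'$ be obtained by reversing the arrows at $i$. For a complex $M$ put $\widetilde M_i=\bigoplus_{t(h)=i}M_{s(h)}$, where $h$ runs over arrows of $\bQ$. Let $\rX_\mu^\circ\subset\rX_\mu$ be the open subset where $\widetilde M_i\to M_i$ is onto. Let $\rX'^\circ_\mu\subset\rX'_\mu$ be the open subset where $M_i\to\widetilde M_i$ is injective. We first show that stable classes can be tested on these subsets.

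\begin{lemma}\label{test}
{\rm(a)} For $\mu\ge0$ there are $\rho_1\ge0$ and a morphism $\varsigma:\rX_\mu\to\rX^\circ_{\mu+\deg\rho_1}$ with $\varsigma(M)\sim M\oplus W_{\rho_1}$. It is equivariant along a homomorphism of the acting groups.

{\rm(b)} Let $\Lambda$ be a family of linear forms of degree $\nu$. It is an effective stable class if and only if, for every $\mu=\nu+\deg\rho\ge0$, the functions $\Lambda_u(K_{-\rho}\diamond-)$ on $\rX^\circ_\mu(k_u)$ are the traces of an effective class. It is simple if and only if, in addition, $\Lambda\ne0$ and each of these classes is zero or lies in $v^{m(\mu,\mu)/2}\Irr(\rX_\mu^\circ)$.

The same statements hold for $\bQ'$ and the subsets $\rX'^\circ_\mu$.
\end{lemma}

\begin{proof}
(a) Choose an arrow $h:j\to i$. Let $W$ be the acyclic complex freely generated by the graded space $M_i$, and add it to $M$ at the vertex $j$. The identity on generators extends to a surjective chain map $W\to M_i$. Take it as the new block of $x_h$, and let the other new blocks be zero. This defines $\varsigma$, and \eqref{block} applies. For $\bQ'$ use the dual construction.

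(b) The conditions are clearly necessary. Assume that they hold. Fix $\rho$, and choose $\rho_1$ and $\varsigma$ for $\mu=\nu+\deg\rho$. Up to a power of $v^{1/2}$, the pull-back by $\varsigma$ of the given class on $\rX^\circ_{\mu+\deg\rho_1}$ is the required class $\Lambda^\rho$. So $\Lambda$ is a stable class.

Write $\Lambda^\rho=\sum c_{\rho',S}I_{\rho',S}$, with $\rho'\geq0$. By \eqref{shift}, $I_{\rho'+\rho_1,S}$ occurs in $\Lambda^{\rho+\rho_1}$ with the coefficient $c_{\rho',S}$. Its pull-back by $\varsigma$ is nonzero, so its restriction to the open subset is nonzero. Distinct simple perverse sheaves which are nonzero on an open subset have distinct simple restrictions. Hence the $c_{\rho',S}$ are among the coefficients of the restriction of $\Lambda^{\rho+\rho_1}$, with respect to the normalized simple classes. Both assertions follow.
\end{proof}

\begin{proposition}\label{reflection}
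The automorphism $T_i$ is geometric from $\bQ$ to $\bQ'$.
\end{proposition}

\begin{proof}
Let $\sR$ be the reflection functor \cite{BGP}, which replaces $M_i$ by $\ker(\widetilde M_i\to M_i)$. It is an exact equivalence between the extension closed subcategories given by the $\rX^\circ_\mu$ and the $\rX'^\circ_{s_i\mu}$. Also, $s_i$ carries the Euler form of $\bQ$ to that of $\bQ'$. So $\sR$ respects the twisted Hall products of these subcategories.

We compute the class of $\sR M$ for $M\in\rX_\mu^\circ$. Write $\rk M=(\gamma,\gamma')$, $H^0(M)=A\oplus S_i^a$ and $H^1(M)=B\oplus S_i^b$, where $A,B$ have no summand $S_i$. The cohomology sequence of $0\to(\sR M)_i\to\widetilde M_i\to M_i\to0$ gives
$$H^0(\sR M)\cong\sR A\oplus S_i^b,\qquad H^1(\sR M)\cong\sR B\oplus S_i^a.$$
The map $\widetilde M_i\to M_i$ is onto on boundaries. So on cycles of degree $0$ it has a cokernel of dimension $a$. Hence the cycles of degree $0$ in $\sR M$ have dimension vector
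$$s_i(\gamma+\hat A+ai)+ai=s_i\gamma+s_i\hat A.$$
Subtracting the cohomology, and arguing in the same way in degree $1$, we find $\rk\sR M=(s_i\gamma-bi,s_i\gamma'-ai)$.

Define a linear bijection $\Psi_u:\cD\cH_u\to\cD\cH'_u$ by
$$[\rho;A\oplus S_i^a,B\oplus S_i^b]\mapsto[s_i\rho-(bi,ai);\sR A\oplus S_i^b,\sR B\oplus S_i^a].$$
We have just shown that $\Psi_u[M]=[\sR M]$ for $M\in\rX^\circ_\mu$. By \eqref{K action}, $\Psi_u$ carries left and right multiplication by $K_\rho$ to multiplication by $K_{s_i\rho}$. By Lemma \ref{test}(a), the elements $K_\rho*[M]$ with $M$ in some $\rX^\circ_\mu$ span $\cD\cH_u$. So $\Psi_u$ is an algebra isomorphism.

We check $\Psi_u\phi_u=\phi'_uT_i$ on generators. For $K_\rho,E_i,F_i$ it is immediate from the definition. Let $j\ne i$ and $n=-a_{ij}$. A representation of $\bQ'$ of dimension $ni+j$ is a linear map $k_u^n\to k_u^n$, and it is isomorphic to $\sR S_j$ exactly when its kernel $N$ is zero. For $r+s=n$, the value of $v^r\theta_i^{(r)}\theta_j\theta_i^{(s)}$ at this representation is $v^{s(s-1)}$ times the number of $s$-dimensional subspaces of $N$. By the Gaussian binomial theorem,
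$$\Big(\sum_{r+s=n}(-1)^sv^r\theta_i^{(r)}\theta_j\theta_i^{(s)}\Big)_u=1_{\sR S_j}.$$
Since $a_{\sR S_j}=v^2-1$, this says that $\phi'_uT_i(E_j)=v^{-1/2}[\sR S_j]$. The computation for $F_j$ is the same.

Finally, $\sR$ is an isomorphism of stacks $[\rX^\circ_\mu/\rG_\mu]\cong[\rX'^\circ_{s_i\mu}/\rG_{s_i\mu}]$. It gives a bijection $L\mapsto L'$ between their sets $\Irr$, with
$$v^{\dim\rG_\mu}L_u(M)=v^{\dim\rG_{s_i\mu}}L'_u(\sR M).$$
The number $\dim\rG_\mu-\frac12m(\mu,\mu)=\frac12\sum_j\langle\mu^j,\mu^j\rangle$ is preserved by $s_i$. So $\sR$ matches the classes $v^{m(\mu,\mu)/2}L$ with their analogues for $\bQ'$. Since $\Psi_u(K_{-\rho}\diamond[M])=K_{-s_i\rho}\diamond[\sR M]$, the conditions of Lemma \ref{test}(b) for $\Lambda'$ and for $\Lambda'\circ\Psi$ are equivalent.
\end{proof}

\subsection{Invariance of the basis}

\begin{theorem}\label{symmetry}
The basis $\bB$ does not depend on the acyclic orientation of $\bQ$. It is permuted by all $T_i$, by $\omega$ and by $\sigma$. The same holds for its image in $\bU$.
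\end{theorem}

\begin{proof}
The first statement follows from Propositions \ref{Fourier} and \ref{intrinsic}. If $i$ is not isolated, choose an acyclic orientation in which it is a sink. Propositions \ref{Fourier} and \ref{reflection} then show that
\begin{equation}\label{T geometric}
T_i\text{ is geometric from }\bQ\text{ to }\bQ.
\end{equation}
So $T_i(\bB)=\bB$ by Proposition \ref{intrinsic}. If $i$ is isolated, attach a new vertex to it and use Proposition \ref{first properties}(d).

Exchanging the two degrees is an isomorphism $\rX_{(\nu^0,\nu^1)}\cong\rX_{(\nu^1,\nu^0)}$. Transposition is an isomorphism from $\rX_\nu$ to the variety $\rX_\nu$ of $\bQ^{\rm op}$. Both preserve $\sim$ and $m(\nu,\nu)$, and both exchange the two components of the rank. The first induces an automorphism of $\cD\cH_u$ compatible with $\omega$. The second induces an anti-isomorphism compatible with $\sigma$. Both carry $K_{(\gamma,\gamma')}\diamond-$ to $K_{(\gamma',\gamma)}\diamond-$, so they give bijections on simple stable classes. Thus $\Xi(\bQ)\circ\omega=\Xi(\bQ)=\Xi(\bQ^{\rm op})\circ\sigma$. We conclude by Proposition \ref{intrinsic} and the first statement. All these maps descend to $\bU$.
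\end{proof}

\section{Positivity}\label{sec:positivity}

We call the braid group translates of the $E_i$ and $F_i$ the \emph{real root vectors}. Recall that $\bU^{\re}$ is the $\cZ$-subalgebra generated by them and by all $K_\rho$, and that $\bB^{\re}=\bB\cap\bU^{\re}$. For a reduced expression $w=s_{i_1}\cdots s_{i_n}$, let $\bU^+(w)$ be the span of the ordered monomials in the elements $T_{i_1}\cdots T_{i_{k-1}}(E_{i_k})$. Put $\bU^-(w)=\omega\bU^+(w)$.

\begin{theorem}\label{positivity}
{\rm(a)} We have $\bU^{\re}\subset\cZ\bB$.

{\rm(b)} Every product of elements of $\bB^{\re}$ lies in $\cZ_+\bB$.

{\rm(c)} The set $\bB^{\re}$ is stable under the braid group and contains all real root vectors. It contains the rescaled dual canonical basis of $\bU^\pm(w)$ for every $w$. It contains $\bB\cap\tU_J$ whenever $\bQ_J$ is Dynkin.
\end{theorem}

\begin{proof}
By Proposition \ref{first properties}(d), statements (a) and (b) for a quiver imply them for its full subquivers. So in their proof we assume that $\bQ$ has no isolated vertex.

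For a stable class $\Lambda$ and homogeneous $x\in\tU_\cR$, let $\Lambda\cdot x$ be the family of forms $z\mapsto\Lambda_u(\phi_u(x)*z)$. Call $x$ \emph{positive} if $\Lambda\cdot x$ is an effective stable class whenever $\Lambda$ is one. Products of positive elements are positive. A positive element $x$ lies in $\cZ_+\bB$, because its coordinate $\{\Lambda_{\rho,L},x\}$ is the weight polynomial of the effective class $(\Lambda_{\rho,L}\cdot x)^0\in\bK(\pt)$.

For $x\in\hU_{\cR,\nu}$, the class $(\Lambda\cdot x)^\rho$ equals $(\Res\Lambda^\rho)(x)$ up to a power of $v^{1/2}$. So Proposition \ref{Res} gives the following criterion.
\begin{itemize}
\item[($*$)] An element $x\in\hU_{\cR,\nu}$ is positive if $f(x)$ is effective for every $\nu'$ and every basis element $f=I_{\rho,S}$ of $\bK^{\ad}(\rX_\nu\times\rX_{\nu'})$.
\end{itemize}

(a) The $K_\rho$ are clearly positive. The $E_i,F_i$ are positive by ($*$), since for them $f(x)=v^{-1/2}f$. Let $\Psi$ be the family of isomorphisms given by \eqref{T geometric}. Then
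$$(\Lambda\cdot T_ix)\circ\Psi=(\Lambda\circ\Psi)\cdot x,$$
so $x$ is positive if and only if $T_ix$ is. Hence all real root vectors are positive. Thus $\bU^{\re}$ is spanned over $\cZ$ by positive elements, and (a) follows.

(b) It suffices to show that each $\bb\in\bB^{\re}$ is positive. After applying some $K_\rho\diamond-$, we may assume that $\bb=\bb_{0,L}$, of degree $\nu$. Let $f$ be as in ($*$), and write
$$f(\bb)=\sum c_{\rho',S'}I_{\rho',S'}\in\bK^{\ad}(\rX_{\nu'})_\cR.$$
We prove three facts about each coefficient $c=c_{\rho',S'}$.

First, $c\in\cZ$. Indeed, $f=\Lambda^0$ for a simple stable class $\Lambda$ of $\bQ\sqcup\bQ$, and $f(\bb)=(\Lambda\cdot(\bb\otimes1))^0$. By the proof of (a) for $\bQ\sqcup\bQ$, the element $\bb\otimes1$ is a $\cZ$-linear combination of positive elements of the same degree.

Second, $c\in\bA$ and $c(\infty)\ge0$. Consider a term $K_{\rho_1}\diamond s_{L_1}$ in the expansion \eqref{expansion} of $\bb$. By \eqref{shift}, $f(K_{\rho_1}\diamond s_{L_1})$ is zero or equals $f_1(s_{L_1})$ for another basis element $f_1$. By Lemma \ref{standard} and the trace formula, $f_1(s_{L_1})$ is $v^{m(\nu',\nu')/2}$ times the class of $\pr_{2!}(T\otimes\pr_1^*L_1)$, where $T$ is the simple perverse sheaf underlying $f_1$. By Lemma \ref{orthogonality}(a), its coefficients in the basis $I_{\rho',S'}$ lie in $\bbZ[v^{-1}]$ and have nonnegative constant terms. The claim follows from \eqref{expansion}.

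Third, $\bar c\in\bA$. Indeed, $\overline{f(\bb)}=\bar f(\bb)$ by Lemma \ref{contraction} and Proposition \ref{first properties}(a). The bar-involution permutes the basis elements, so the second fact applies to $\bar f$.

A Laurent polynomial $c$ with $c,\bar c\in\bA$ is constant. Hence $c=c(\infty)\in\bbN$, and $\bb$ is positive by ($*$).

(c) The first sentence follows from Theorem \ref{symmetry}, since $E_i,F_i\in\bB$.

By Kimura \cite[\S4]{Ki}, a subset of the dual canonical basis is a basis of the quantum unipotent subgroup attached to $w$. Its elements are $\bbZ[v^{\pm1}]$-linear combinations of dual PBW monomials. For Lusztig's form, these monomials are, up to powers of $v$, the ordered products of the elements $(1-v^{-2})\theta_\beta$, where the $\theta_\beta$ are Lusztig's root vectors \cite[\S38.2]{Lu93}. Up to a unit of $\cZ$, the element $(1-v^{-2})\theta_\beta^+$ is the corresponding $T_{i_1}\cdots T_{i_{k-1}}(E_{i_k})$. Together with Proposition \ref{first properties}(b), this proves the statement for $\bU^+(w)$. The argument for $\bU^-(w)$ is the same.

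Let $\bQ_J$ be Dynkin. Taking for $w$ the longest element of its Weyl group, we see that the basis elements $\bb^\pm$ in the two halves of $\tU_J$ lie in $\bU^{\re}$. By (a), the products $K_\rho\diamond(\bb^+\bb^-)$ with $\rho\ge0$ supported on $J$ lie in $\cZ\bB$. By \eqref{shift}, such a product pairs to zero with $I_{\rho',L}$ unless $\rho\le\rho'$. For $\rho'=\rho$ the pairings form the identity matrix, because
$$\Res^{(\alpha,\beta)}_{(\alpha,0),(0,\beta)}I_{0,L_b\boxtimes L_{b'}}=I_{0,L_b}\boxtimes I_{0,L_{b'}}.$$
So in each degree, the transition matrix from these products to the $\bb_{\rho,L}$ with $\rho\geq0$ is unitriangular over $\cZ$. Inverting it gives $\bB\cap\tU_J\subset\bU^{\re}$.
\end{proof}

\section{Comparison with the Dynkin case}\label{sec:comparison}

\subsection{Dynkin quivers}

Let $\bQ$ be Dynkin. In \cite{FLX}, $\rC_{\underline e}$ is the variety of differentials on a fixed pair of projective representations. The coalgebra $\cK^{ss}$ has a basis $I_M$, given by the intersection complexes of the orbits in these varieties. The algebra $\cD\cK^{ss,*,\red}$ is the reduced localization of its dual $\cK^{ss,*}$. The basis of \cite[Theorem 1.3]{FLX} consists of the products of a Cartan monomial and an element $I_M^*$, where $M$ has no contractible summand.

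\begin{proposition}\label{Dynkin}
There is an algebra isomorphism
$$\cR\otimes_{\bbZ[v^{\pm1}]}\cD\cK^{ss,*,\red}\cong\cD\cK^{*,\red}.$$
Up to powers of $v^{1/2}$, it carries the basis of \cite[Theorem 1.3]{FLX} to the image of $\bB$. In particular, that basis has structure constants in $\bbN[v^{\pm1}]$.
\end{proposition}

\begin{proof}
Projective representations are rigid. So the quotient stack of $\rC_{\underline e}$ is the open substack of projective complexes in $[\rX_\nu/\rG_\nu]$, for the appropriate $\nu$. Since $\bQ$ is Dynkin, every element of $\Irr(\rE_\mu)$ is a twist of an element of $\cL_\mu$. Hence numerical equivalence only identifies twists.

The sheaves $\IC(\rho,L)$ are the intersection complexes of the $\sim$-classes. By \cite[Lemma 4.2]{Bri}, a $\sim$-class contains at most one isomorphism class $M$ of projective complexes. So restriction to $\rC_{\underline e}$ sends $I_{\rho,L}$ to $I_M$ times a power of $v^{1/2}$ if $M$ exists, and to zero otherwise. This restriction commutes with the two functors $\Res$, since on traces both evaluate a function at the Hall product $M*N$; see \eqref{trace of Res} and \cite[\S4]{FLX}.

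By transposition we get an algebra embedding $\cR\otimes\cK^{ss,*}\to\cK^*$. It sends $I_M^*$ to $\bb_{\rk M,L}$ times a power of $v^{1/2}$, where $L$ corresponds to the cohomology of $M$. The elements inverted in \cite{FLX} are the stalk functionals at contractible complexes, so they go to the $K_{(\hat P,0)}$ and $K_{(0,\hat P)}$. Each $L$ comes from exactly one $M$ without contractible summands. So the induced map of reduced localizations matches the two bases. The last statement follows from Theorem \ref{positivity}.
\end{proof}

The last statement corrects the remark at the end of \cite[\S7]{FLX} that this basis is not positive. By \eqref{Cartan}, the terms subtracted there all vanish.

\subsection{Kronecker quivers}

Denominators in the commutators of dual canonical basis elements were observed in \cite{BG}. The following case shows why Theorem \ref{positivity}(b) cannot be extended to all of $\bB$.

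\begin{proposition}\label{Kronecker}
Let $\bQ$ have two vertices and $a\ge2$ arrows $1\to2$. The elements
$$\bb^+=\frac{v^{a/2}E_1E_2-v^{-a/2}E_2E_1}{v^a-v^{-a}},\qquad\bb^-=\omega(\bb^+)$$
belong to the rescaled dual canonical bases of the two halves, and
$$\bb^+\bb^--\bb^-\bb^+=\frac{v^{-1}-v}{[a]}(K_1K_2-K_1'K_2').$$
Hence no basis of $\tU$ or $\bU$ which contains $\bb^\pm$, $K_1K_2$ and $K_1'K_2'$ has all its structure constants in $\cZ$.
\end{proposition}

\begin{proof}
Let $\delta$ be the sum of the two vertices, so that $\rE_\delta=\mathbb A^a$. Lusztig's sheaves on it are the skyscraper at $0$ and the shifted constant sheaf. The normalized class of the latter has trace $v^{1-a/2}$. The nonzero points give representations $R_z$, indexed by the $v^{a-1}[a]$ points $z\in\mathbb P^{a-1}(k_u)$. From the definition of the product,
$$\phi_u(\bb^+)=\frac{v^{-a/2}}{[a]}\sum_z[R_z].$$
So $\bb^+$ is the basis element dual to the constant sheaf.

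We have $\Hom(R_z,R_{z'})=0$ for $z\ne z'$, and $\Hom(R_z,R_z)=k_u$. By \eqref{cross},
$$\phi_u(\bb^+\bb^-)=\frac{v^{-a}}{[a]^2}\sum_{z,z'}[R_z\oplus R_{z'}^*]+\frac{v-v^{-1}}{[a]}K_{(0,\delta)}.$$
The formula for $\bb^-\bb^+$ has $K_{(\delta,0)}$ in place of $K_{(0,\delta)}$. So the asserted identity holds after applying every $\phi_u$. By Theorem \ref{realization}, it holds in $\tU$. Finally, $(v-v^{-1})/[a]\notin\cZ$ for $a\ge2$.
\end{proof}

In particular, for this quiver the restriction functors do not map the $\cZ$-span of the $\cI_\nu$ into the span of their external products, even up to twists. This is why Theorem \ref{realization} uses numerical equivalence and the ring $\cR$.

\end{document}
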